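\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Generation by Random Word Values]
{Generation of Finite Simple Groups by Random Word Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the values of two non-commuting words at a random pair of elements of a large finite simple group generate the group with probability tending to $1$. The new case is that of classical groups of unbounded rank, over arbitrary finite fields. The proof also gives estimates for the eigenvalues and characteristic polynomials of word values.
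\end{abstract}

\maketitle

\section{Introduction}

Write $F_d$ for the free group with basis $a_1,\ldots,a_d$. A tuple $x=(x_1,\ldots,x_d)$ in a group $G$ determines a homomorphism $w\mapsto w(x)$ from $F_d$ to $G$, and we write $H(x)$ for the image of a subgroup $H$. When $G$ is a finite (nonabelian) simple group and $x$ is uniformly random, the distribution of a single value $w(x)$ is the subject of \cite{LS1}, \cite{LS2}, \cite{LST} and many other papers. Our concern is the subgroup generated by the values of several words at the same $x$.

By theorems of Dixon \cite{D}, Kantor and Lubotzky \cite{KaL}, and Liebeck and Shalev \cite{LiS}, two random elements generate $G$ with probability tending to $1$. By \cite{DPSS}, they satisfy any given non-trivial relation with probability tending to $0$. Both facts are cases of one question: do the values of two given words almost always generate $G$? Commuting words have values in a cyclic subgroup. We prove that there is no other obstruction.

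\begin{thm}\label{main}
Let $w_1,w_2\in F_2$ be words which do not commute. If $G$ is a finite simple group and $x\in G^2$ is uniformly random, then $w_1(x)$ and $w_2(x)$ generate $G$ with probability tending to $1$ as $|G|\to\infty$.
\end{thm}

Thus, for each $L$, almost every pair in a large simple group has the property that \emph{any} two non-commuting words of length at most $L$ in that pair again generate the group. This is a finite counterpart of the strongly dense free subgroups of algebraic groups constructed by Breuillard, Green, Guralnick and Tao \cite{BGGT1}.

For groups of Lie type of bounded rank, Theorem~\ref{main} is a known consequence of strong density; see the non-concentration estimates of \cite{BGGT2} and the paper of Breuillard, Guralnick and Larsen \cite{BGL}. Those arguments count points on varieties and need the field to be large compared with the rank. The question for symmetric groups was taken up by Reiter \cite{R}, and the alternating case follows from \cite{CGTV}, as we recall at the end of the paper. For linear groups of large rank, Shomroni and Ta Shma \cite{ST} estimate the probability that $H(x)$ preserves a subspace of fixed dimension. What is left is the generation problem for classical groups of unbounded rank, which we solve for any number of variables.

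\begin{thm}\label{classical}
Let $H$ be a nonabelian subgroup of $F_d$. Let $G$ be a finite special linear, special unitary, symplectic or orthogonal group $\Omega$ in dimension $n$, and let $x\in G^d$ be uniformly random. Then $\Pr(H(x)=G)\to1$ as $n\to\infty$, uniformly in the field.
\end{thm}

The plan of the proof comes from the work of Larsen and Shalev on power words \cite{LS2}. They show that a word value avoids a small set of bad elements by discarding atypical arguments and bounding the fibers that remain. Typical elements are recognized by the factors of their characteristic polynomials and the absence of relations among their eigenvalues. Our bad elements are those of maximal subgroups. In Section 3 we find eigenvalues of $w(x)$ which satisfy no unexpected relation, and in Section 4 we bound the fibers of the map from $x$ to the characteristic polynomial of $w(x)$. These results exclude most families of maximal subgroups.

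The main difficulty is irreducibility. Revealing $x$ one vector at a time controls only subspaces whose dimension is a small fraction of $n$, depending on the words. In Section 5 we show instead that a large invariant subspace forces the existence of an essentially unique almost invariant subspace, and that no such subspace survives a random perturbation of $x$ of bounded rank. We do not obtain a good rate of convergence in Theorem~\ref{classical}; the loss occurs in Proposition~\ref{isolated}.

\section{Small Subspaces}

From now on, $G$ is one of $\SL_n(q)$, $\SU_n(\sqrt q)$, $\Sp_n(q)$, $\Omega^\epsilon_n(q)$, acting on $V=\F_q^n$, where $q=p^\nu$. In the last case $q$ is odd if $n$ is odd. We write $(\cdot,\cdot)$ for the invariant pairing and $Q$ for the invariant quadratic form. A \emph{form} is a possibly degenerate Hermitian, alternating or quadratic form, according to the type of $G$; in the linear case the only form is $0$. The integer $d$ and all words are fixed, and $n$ is large in terms of the fixed data. All estimates are uniform in $q$.

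We use two consequences of Witt's theorem. For the first see \cite[Lemma~2.4]{LT}, allowing a factor $2$ for the passage to $\Omega$; the second follows from \cite[Lemmas~2.1, 2.2]{EJ}.
\begin{enumerate}
\item[(O1)] If $\dim U=k\le n/3$ and $v\notin U$, the orbit of $v$ under the pointwise stabilizer of $U$ in $G$ has at least $q^{n-k-3}$ elements.
\item[(O2)] For fixed $k$, the $G$-orbits of injections $\F_q^k\to V$ correspond by pullback to the forms on $\F_q^k$. If $\Phi(k)$ is the number of these forms, each orbit has $(1+o(1))q^{nk}/\Phi(k)$ elements.
\end{enumerate}

By (O1), every orbit of independent $k$-tuples in $V$, with $k\le n/3$, has at least $q^{nk-3k^2}$ elements. The same holds in $V^*$, which is the twist of $V$ by an automorphism of $G$.

When $G=\Sp_n(q)$ and $p=2$, we need a third module: the $(n+1)$-dimensional space $V^{\mathrm{quad}}$ of quadratic forms whose polarization is a multiple of $(\cdot,\cdot)$. The squares of linear forms make up a hyperplane, semilinearly isomorphic to $V$. If a $k$-dimensional subspace is not in this hyperplane, its pointwise stabilizer is the stabilizer of $k-1$ independent vectors in a subgroup $\mathrm O_n^\pm(q)$. This subgroup has index $q^{n/2}(q^{n/2}\pm1)/2\ge q^{n-2}$, so the same orbit bound holds.

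In the rest of this section, subspaces lie in any one of these modules. The \emph{excess} of a subspace $W$ is
$$\ex(W)=\sum_{i=1}^d\dim(W\cap x_iW)-\dim W.$$

\begin{defn}
The tuple $x$ is \emph{sparse} if $\ex(W)\le 12d(\dim W)^2/n$ for every subspace $W$ of each of these modules.
\end{defn}

\begin{lemma}\label{sparse}
For $1\le k\le n/3$, the expected number of $k$-dimensional subspaces of excess at least $s$ is at most $q^{6dk^2-ns}$. The tuple $x$ is sparse with probability $1-O(nq^{-n/2})$.
\end{lemma}

\begin{proof}
There are at most $q^{(n+1)k}$ choices of $W$. For each $i$ there are at most $q^{2k^2}$ choices of a subspace $W_i\le W$ and an injection $W_i\to W$, and $x_i$ extends this injection with probability at most $q^{3k^2-n\dim W_i}$. Taking $\sum\dim W_i\ge k+s$ gives the first assertion. If the integer $s$ exceeds $12dk^2/n$, the bound is at most $q^{-n/2}$. For $k>n/3$ the inequality defining sparseness is automatic.
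\end{proof}

We use the metric $\rho(U,U')=\dim(U+U')-\dim(U\cap U')$ on subspaces. Adding a fixed subspace, or intersecting with one, does not increase distances.

A \emph{labelled graph} is a finite directed graph with edges labelled by the $a_i$, in which no two edges with the same label have the same initial vertex or the same terminal vertex. Crossing an edge backwards reads $a_i^{-1}$, and labels of paths are written from right to left. For a letter $b=a_i^{\pm1}$, let $S_b$ be the set of vertices from which $b$ can be read.

Suppose that the vertices are ordered and that each vertex $v$ carries a subspace $U_v$. Put $U_S=\sum_{v\in S}U_v$, and let $W$ be the sum of all the $U_v$. Let $\delta(v,S)$ be the codimension in $U_v$ of its intersection with $\sum_{v'\in S,\,v'<v}U_{v'}$, and let $\delta(v)$ be this number when $S$ is the whole vertex set. Thus $\delta(v,S)\ge\delta(v)$. Finally, let $\Delta$ be the sum of $\rho(x_iU_v,U_{v'})$ over all edges $v\to v'$, where $a_i$ is the label of the edge.

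The next lemma is a form of Shearer's inequality. Inequalities of this kind on labelled graphs are developed systematically in \cite{ST}; we need one with an error term.

\begin{lemma}\label{shearer}
With this notation,
$$2\ex(W)+\Delta\ge\sum_v(\deg v-2)\delta(v)+\sum_b\sum_{v\in S_b}\bigl(\delta(v,S_b)-\delta(v)\bigr).$$
\end{lemma}

\begin{proof}
Put $A_i=x_iU_{S_{a_i}}$ and $B_i=U_{S_{a_i^{-1}}}$. Then $A_i\cap B_i\le x_iW\cap W$ and $\sum_i\rho(A_i,B_i)\le\Delta$. Since $2\dim(A_i\cap B_i)=\dim A_i+\dim B_i-\rho(A_i,B_i)$,
$$2\ex(W)+\Delta\ge\sum_b\dim U_{S_b}-2\dim W.$$
Now $\dim U_S=\sum_{v\in S}\delta(v,S)$, and $v$ lies in $\deg v$ of the sets $S_b$.
\end{proof}

\begin{prop}\label{small}
Let $w,w'$ be non-commuting words of total length at most $L$, and put
$$\partial_xU=\rho(U,w(x)U)+\rho(U,w'(x)U).$$
There is $C=C(w,w')$ such that, if $x$ is sparse, $U\ne0$ and $\dim U\ge C\,\partial_xU$, then $\dim U\ge n/(48dL^2)$.
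\end{prop}

\begin{proof}
Take the Stallings graph \cite{St} of $\langle w,w'\rangle$, a labelled graph with at most $L$ vertices. Choose a spanning tree and put $U_v=g_v(x)U$, where $g_v$ labels the path in the tree from the base vertex to $v$. Each edge contributes to $\Delta$ a term $\rho(U,g(x)U)$ with a fixed $g\in\langle w,w'\rangle$. Hence $\Delta\le\frac12C\,\partial_xU$ for a suitable $C$.

Delete leaves until none remain. The resulting graph has rank $2$, so it has a vertex of degree at least $3$, which we put first. With $k=\dim U$, Lemma~\ref{shearer} gives $2\ex(W)\ge k-\Delta\ge k/2$. As $\dim W\le Lk$, sparseness gives $k/4\le12dL^2k^2/n$.
\end{proof}

Let $w=b_\ell\cdots b_1\neq1$ be cyclically reduced. Let $\Gamma_w$ be the cycle with vertex set $\mathbb Z/\ell\mathbb Z$ in which $b_v$ is read from $v-1$ to $v$, and let $w_v$ be the rotation of $w$ read from $v$. No non-trivial element of $F_d$ is conjugate to its inverse. So if $w$ is not a proper power, then
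\begin{equation}\label{rot}
w_v\ne w_{v'}^{\pm1}\qquad\text{whenever }v\ne v'.
\end{equation}

\begin{lemma}\label{direct}
Suppose that $w$ is not a proper power and $w(x)U=U$. Put $U_v=(b_v\cdots b_1)(x)U$. If the sum $W=U_0+\cdots+U_{\ell-1}$ is not direct, then $\ex(W)>0$.
\end{lemma}

\begin{proof}
Suppose $\ex(W)\le0$. Applied to $\Gamma_w$, Lemma~\ref{shearer} shows that $\delta(v,S_b)=\delta(v)$ for all $v\in S_b$ and all orderings. Let $T$ be a set of vertices not containing $v$, and let $b=b_{v+1}$. Putting $T$ first and $v$ next, and then applying $b(x)$, we get
$$\dim(U_v\cap U_T)=\dim(U_v\cap U_{T\cap S_b})=\dim(U_{v+1}\cap U_{T'}).$$
Here $T'$ is the set of vertices reached from $T$ by reading $b$; it does not contain $v+1$. Start with all vertices other than $v$, and repeat $\ell$ times. By (\ref{rot}), $w_v$ cannot be read from any other vertex, so the final set is empty. Hence $U_v$ meets the sum of the other subspaces trivially.
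\end{proof}

\section{Eigenvalues of Typical Word Values}

In this section and the next, $w\neq 1$ is cyclically reduced of length $\ell$ and is not a proper power. For a monic polynomial $P$ with $P(0)\neq0$, let $P^*$ be obtained by replacing each root $\lambda$ by $\lambda^{-1}$, or by $\lambda^{-\sqrt q}$ in the unitary case.

We begin with a moment computation. For related computations see \cite{EJ} and \cite{EPS}.

\begin{prop}\label{moment}
Fix $m$, and let $A\in\GL_m(q)$ have characteristic polynomial $P$. Unless $G$ is linear, assume that $P$ and $P^*$ are coprime. Then the expected number of $w(x)$-invariant subspaces on which $w(x)$ is similar to $A$ is $(1+o(1))/|C_{\GL_m(q)}(A)|$, uniformly in $A$.
\end{prop}

\begin{proof}
Let $E=\F_q^m$. We must show that the expected number of injections $\iota_0\colon E\to V$ with $w(x)\iota_0=\iota_0A$ is $1+o(1)$. Put $\iota_v=(b_v\cdots b_1)(x)\iota_0$. By Lemmas~\ref{direct} and \ref{sparse}, those for which $\iota=(\iota_0,\ldots,\iota_{\ell-1})\colon E^\ell\to V$ is not injective contribute at most $q^{O(1)-n}$.

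The remaining contribution is the sum, over injections $\iota$, of the probability that $b_v(x)\iota_{v-1}=\iota_v$ for $1\le v\le\ell$, where $\iota_\ell=\iota_0A$. Suppose that $\ell_i$ edges of $\Gamma_w$ have label $a_i$. Then $x_i$ is required to carry one injection $E^{\ell_i}\to V$ to another. Call the pulled-back form on $E^\ell$ \emph{compatible} if, for every $i$, these two injections induce the same form. If there are $Z$ compatible forms, then by (O2) our sum is
\begin{equation}\label{sum}
(1+o(1))\,Z\,\Phi(m\ell)^{-1}\prod_i\Phi(m\ell_i).
\end{equation}
This settles the linear case.

In the other cases, a form on $E^j$ consists of a form on each summand and an arbitrary pairing for each unordered pair of summands. So $\Phi(mj)=\Phi(m)^jq^{m^2\binom j2}$. Compatibility requires the $\ell$ forms on the summands to be equal and $A$-invariant. As $P$ and $P^*$ are coprime, they must vanish. (An invariant quadratic form in characteristic $2$ with zero polarization is the square of an invariant linear form, and $P(1)\neq0$.)

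To count the pairings, form the labelled graph whose vertices are the unordered pairs of distinct vertices of $\Gamma_w$, and whose edges are the unordered pairs of distinct edges with the same label. Each edge imposes a bijective relation between the pairings at its ends. If this graph had a cycle, with label $z$, then $z^2$ would be a non-trivial element of $\langle w_v\rangle\cap\langle w_{v'}\rangle$ for some $v\ne v'$, contrary to (\ref{rot}). It is therefore a forest, and
$$Z=q^{m^2\left(\binom\ell2-\sum_i\binom{\ell_i}2\right)}.$$
Hence (\ref{sum}) equals $1+o(1)$.
\end{proof}

\begin{defn}
An eigenvalue $\lambda$ of $g\in G$ is \emph{$k$-isolated} if the following hold.
\begin{enumerate}
\item[(i)] It is a simple root of the characteristic polynomial.
\item[(ii)] If $\gamma\lambda^{p^i}$ is an eigenvalue, where $\gamma\in\F_{q^k}$ and $i\ge0$, then $\gamma=1$ and $\nu\mid i$.
\item[(iii)] If $G$ is linear, no $\lambda^{-p^i}$ is an eigenvalue.
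\end{enumerate}
\end{defn}

The next proof follows the exclusion, in \cite[\S3]{LS2}, of pairs of eigenvalues whose ratio is a root of unity.

\begin{prop}\label{isolated}
Fix $k\ge1$ and $\epsilon>0$. There is $B$ such that, with probability at least $1-\epsilon$, the element $w(x)$ has two $k$-isolated eigenvalues whose degrees over $\F_q$ are distinct primes not exceeding $B$.
\end{prop}

\begin{proof}
Let $K=\F_{q^k}$ and let $e\ge e_0$ be prime, where $e_0>k$ is large. Call $\lambda\in\F_{q^e}^\times$ \emph{generic} if the $2e\nu$ elements $\lambda^{\pm p^i}$, $0\le i<e\nu$, are distinct modulo $K^\times$. Since $K\cap\F_{q^e}=\F_q$, a non-generic element satisfies $\lambda^{p^i\pm1}\in\F_q^\times$ with $i\le e\nu/2$ and a non-zero exponent. There are $O(eq^{e/2+2})$ such elements. The minimal polynomial $P$ of a generic element has degree $e$, and $P\ne P^*$. Let $\cP_e$ contain one member of each such pair $\{P,P^*\}$, so that $q^e/3e\le|\cP_e|\le q^e/e$.

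Let $X_P$ be the number of invariant subspaces on which $w(x)$ has characteristic polynomial $P$. For distinct $P\in\cP_e$ and $P'\in\cP_{e'}$, Proposition~\ref{moment} gives
$$\E X_P\sim\frac1{q^e-1},\qquad \E X_PX_{P'}\sim\frac1{(q^e-1)(q^{e'}-1)},$$
$$\E X_P(X_P-1)\sim\frac{q^e(q^e+1)}{|\GL_2(q^e)|}=\frac1{(q^e-1)^2}.$$
Let $I$ be a fixed finite set of primes $e\ge e_0$, and put $X=\sum_{e\in I}\sum_{P\in\cP_e}X_P$. Then $\E X(X-1)\sim(\E X)^2$, and Chebyshev's inequality gives
$$\Pr(X=0)\le3\Bigl(\sum_{e\in I}1/e\Bigr)^{-1}+o(1).$$
Whatever $e_0$ is, we can choose two disjoint sets $I$ for which this is less than $\epsilon/3$. Let $B$ be their largest element.

Now let $\lambda$ be a root of $P\in\cP_e$, with $e\le B$. A \emph{companion} of $P$ is the minimal polynomial $P'$ of an element $\mu=\gamma\lambda^{\pm p^i}$, $\gamma\in K^\times$, subject to $P'\ne P^*$ if $G$ is not linear. We allow $P'=P$. There are at most $2e\nu q^k$ companions. Since $K(\mu)=K(\lambda)$, their degrees lie between $e$ and $ek$. Genericity of $\lambda$ excludes any relation $\mu^{-p^j}=\mu$, so $P'\ne P'^*$.

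If $PP'$ divides the characteristic polynomial of $w(x)$, it is the characteristic polynomial on an invariant subspace. There are at most two similarity types for this subspace, and Proposition~\ref{moment} shows that the event has probability $O(q^{-2e})$. The sum over all $e$, $P$ and $P'$ is $O(\sum_{e\ge e_0}q^{k+1-e})$, which is less than $\epsilon/3$ if $e_0$ is large.

Outside these events, let $\lambda$ be an eigenvalue which is a root of some $P\in\cP_e$. It is simple. Any eigenvalue $\gamma\lambda^{\pm p^i}$ equals some $\lambda^{q^j}$ or, if $G$ is not linear, some $\lambda^{-p^j}$. Genericity now gives (ii) and (iii).
\end{proof}

\section{Fibers of the Characteristic Polynomial}

A finite set $T\subset F_d$ is a \emph{tree} if it contains all suffixes of its elements, including $1$. Let $T_N$ be the set of subwords of $w^N$ and $w^{-N}$. It is a tree, closed under inversion, and $|T_N|\le3\ell^2N$.

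We call $x$ \emph{$(T,s)$-regular} if $\dim\ker f(x)\le s$ for every non-zero $f\in\F_q[F_d]$ supported on $T$. The following lemma uses the trajectory method of \cite{LS1} and \cite{EJ}.

\begin{lemma}\label{regular}
Let $T$ be a tree with $|T|\le n/3$. Let the $x_i$ be independent and uniform in given cosets of $G$ in the full isometry group. The expected number of $v\in V$ for which $(g(x)v)_{g\in T}$ is linearly dependent is at most $q^{3|T|+3}$. Hence $x$ is $(T,s)$-regular with probability at least $1-q^{3|T|+3-s}$.
\end{lemma}

\begin{proof}
Fix $v\ne0$ and reveal the vectors $g(x)v$ in order of the length of $g$. Suppose that those revealed so far are independent and that the next one is $b(x)g(x)v$. Then $g(x)v$ lies outside the subspace on which $b(x)$ is known. By (O1), the new vector falls in the span of the earlier ones with probability at most $q^{2|T|+3-n}$. The expectation is thus at most $1+|T|q^{2|T|+3}\le q^{3|T|+3}$. Every vector of $\ker f(x)$ is counted, so Markov's inequality finishes the proof.
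\end{proof}

An \emph{elementary isometry} is a map $t=1+u\otimes\varphi\colon v\mapsto v+\varphi(v)u$ of the following kind.
\begin{itemize}
\item Linear case: $\varphi(u)=0$.
\item Symplectic case: $\varphi=(\cdot,u)$.
\item Unitary case: $(u,u)=0$ and $\varphi=\theta(\cdot,u)$, for a fixed $\theta=-\bar\theta\ne0$.
\item Orthogonal case: $Q(u)=1$ and $\varphi=-(\cdot,u)$.
\end{itemize}
In each case $t^{-1}=1\pm u\otimes\varphi$, and a product of two elementary isometries lies in $G$.

To choose a \emph{random} elementary isometry fixing a subspace $W$ of bounded dimension, choose $u$, or $(u,\varphi)$ in the linear case, uniformly subject to these conditions and $\varphi|_W=0$. The conditions hold for a proportion at least $q^{-\dim W-2}$ of all choices \cite[Lemma~2.1]{EJ}. Imposing them therefore multiplies the probability of any event by at most $q^{\dim W+2}$.

\begin{prop}\label{fibers}
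There is $c=c(w)>0$ such that each polynomial is the characteristic polynomial of $w(x)$ with probability at most $q^{-cn}$.
\end{prop}

\begin{proof}
We may assume that $a_1^{\pm1}$ occurs in $w$. Write $x=(y_1t,y_2,\ldots,y_d)$, where $t$ is a random elementary isometry and $y$ is independent of $t$ and uniform in the appropriate cosets. Put $N=\lfloor n/30\ell^2\rfloor-1$ and $T=T_{N+1}$, so that $|T|\le n/10$. By Lemma~\ref{regular}, $y$ is $(T,n/2)$-regular except with probability $q^{3-n/5}$. Fix such a $y$, and put $s_g=\varphi(g(y)u)$.

In the linear case let $T^+=T\setminus\{1\}$. In the other cases $s_g$ and $s_{g^{-1}}$ determine each other, and we let $T^+$ contain one element of each inverse pair in $T\setminus\{1\}$. By (\ref{rot}) we can include all $w_v^j$ with $1\le j\le N$. We claim that $(s_g)_{g\in T^+}$ takes each value with probability at most $2q^{2-|T^+|}$.

First let $u$, or $(u,\varphi)$, be unconstrained. Let $\psi$ be the additive character of $\F_q$ defined by the absolute trace. The non-trivial Fourier coefficients of $(s_g)$ are the numbers $\E\psi(\varphi(f(y)u))$, where $f=\sum c_gg\ne0$ is supported on $T^+$. In the linear case such a number equals $\Pr(f(y)u=0)\le q^{-n/2}$.

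In the other cases, after rescaling $f$, it equals $\E\psi((f(y)u,u))$. We have
$$\psi\bigl((f(y)u,u')+(f(y)u',u)\bigr)=\psi\bigl((f^\sharp(y)u,u')\bigr),\qquad f^\sharp=\sum_g(c_gg\pm\bar c_gg^{-1}),$$
where the bar is trivial unless $G$ is unitary. The element $f^\sharp$ is non-zero and supported on $T$. Squaring and differencing gives
$$|\E\psi((f(y)u,u))|^2\le\Pr(f^\sharp(y)u=0)\le q^{-n/2}.$$
All non-trivial coefficients thus have modulus at most $q^{-n/4}\le q^{-|T^+|}$. The claim follows by Fourier inversion, with a factor $q^2$ for the constraint.

The product $w^j(x)$ is obtained from $w^j(y)$ by inserting $t^{\pm1}$ at the initial vertex of each $a_1$-edge of $\Gamma_{w^j}$. These vertices are distinct. Expanding each insertion as $1\pm u\otimes\varphi$, we find for $j\le N$ that
$$\tr w^j(x)=\tr w^j(y)+j\sum_v\pm s_{w_v^j}+R_j.$$
Here $v$ runs over the initial vertices of the $a_1$-edges of $\Gamma_w$, and $R_j$ is a polynomial in the $s_g$ with $g\in T$ and $0<|g|<j\ell$.

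The characteristic polynomial determines these traces. For each $j$ prime to $p$, the equation then determines one coordinate $s_{w_v^j}$ from the other coordinates indexed by words of length at most $j\ell$. There are at least $N/2$ such $j$, so the system has at most $q^{|T^+|-N/2}$ solutions. It holds with probability at most $2q^{2-N/2}$.
\end{proof}

\section{Large Invariant Subspaces}

Let $w$ be as before, with $a_1^{\pm1}$ occurring in it, and let $w'$ be a word which does not commute with $w$. Take $L$, $C$ and $\partial_x$ from Proposition~\ref{small}, and put
$$\sigma=\frac1{48dL^2},\qquad\eta=\frac{\sigma}{100\ell^2}.$$
Call $x$ \emph{typical} if it is sparse and $(T_{\lfloor\eta n\rfloor},\sigma n/4)$-regular. By Lemmas~\ref{sparse} and \ref{regular}, this has probability $1-o(1)$.

A \emph{cylinder of depth $D$} is a non-empty subset of $G^d$ defined by prescribing the restriction of each $x_i$ to a subspace $W_i$ of dimension at most $D$.

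\begin{prop}\label{pinned}
There is an integer $R=R(w,w')$ with the following property. Fix $D$. Let $\mathcal Z$ be a cylinder of depth $D$, and let $Y\le V$ have dimension at least $R$. Then the proportion of $x\in\mathcal Z$ such that $x$ is typical and $Y$ lies in a proper subspace invariant under $w(x)$ and $w'(x)$ is at most $q^{-\sigma n/3}$.
\end{prop}

\begin{proof}
Put $J=\lceil1/\eta\rceil$, $r_j=(10L)^j$ and $R=\lceil Cr_J\rceil$. For $0\le j\le J$ define
$$m_j(x)=\min\{\dim U: Y\le U\le V,\ \partial_xU\le r_j\}.$$
This is non-increasing in $j$. If $x$ is typical, Proposition~\ref{small} gives $m_j(x)\ge\sigma n$. If moreover $Y$ lies in a proper invariant subspace, the same proposition, applied to its annihilator in $V^*$, gives $m_0(x)\le(1-\sigma)n$. So each $x$ to be counted lies, for some $j<J$, in the set
$$\mathcal E_j=\{x\in\mathcal Z\text{ typical}: m_j(x)\le(1-\sigma)n,\ m_j(x)-m_{j+1}(x)\le\eta n\}.$$

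Fix $j$ and put $r=r_j$. Let $z$ be uniform in $\mathcal Z$. Let $\alpha$ and $\beta$ each be a product of $2r$ random elementary isometries fixing $W_1$, all choices being independent. Obtain $x$ and $x'$ from $z$ by replacing $z_1$ by $z_1\alpha$ and $z_1\beta$ respectively. Then $x$ is uniform in $\mathcal Z$ and independent of $(\alpha,\beta)$. Given $z$, the tuples $x$ and $x'$ are independent and identically distributed, so
\begin{equation}\label{cs}
\Pr(x,x'\in\mathcal E_j)\ge\Pr(x\in\mathcal E_j)^2.
\end{equation}
We have $x_1'=x_1\tau$, where $\tau=\alpha^{-1}\beta$ is a product of $4r$ independent factors $1\pm u_s\otimes\varphi_s$. In particular $\tau-1$ has rank at most $4r$, and $|\partial_xU-\partial_{x'}U|\le8Lr$ for all $U$.

Condition on $x\in\mathcal E_j$, and choose a subspace $U$, depending only on $x$, which attains $m_j(x)$. Suppose that $x'\in\mathcal E_j$ and that $U'$ attains $m_j(x')$. Then $U\cap U'$ contains $Y$, and both $\partial_x(U\cap U')$ and $\partial_{x'}(U\cap U')$ are at most $2r+8Lr\le r_{j+1}$. By the definition of $\mathcal E_j$, it has codimension at most $\eta n$ in each of $U$ and $U'$. Thus $\rho(U,U')\le2\eta n$. With $N=\lfloor\eta n/r\rfloor$, the triangle inequality gives
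\begin{equation}\label{upper}
\rho\bigl(w^N(x)U,\,w^N(x')U\bigr)\le Nr+2\rho(U,U')+Nr\le6\eta n.
\end{equation}
This inequality does not involve $U'$. We show that it is very unlikely.

The product $w^N(x')$ is obtained from $w^N(x)$ by inserting $\tau^{\pm1}$ to the left of certain distinct suffixes $g$ of $w^N$, one for each letter $a_1^{\pm1}$. Hence $w^N(x')=w^N(x)\pi$, where
$$\pi=(1\pm u'_\kappa\otimes\varphi'_\kappa)\cdots(1\pm u'_1\otimes\varphi'_1),\qquad 4rN\le\kappa\le4rN\ell\le\sigma n/25.$$
Each $(u_i',\varphi_i')$ has the form $(g(x)^{-1}u_s,\varphi_s\circ g(x))$, and different $i$ give different pairs $(g,s)$.

A linear dependence among the $u'_i$ modulo $U$ is a relation $\sum_sf_s(x)u_s\in U$, where the $f_s$ are supported on $T_N$ and are not all zero. There are fewer than $q^\kappa$ choices of coefficients. Fix one, choose $s$ with $f_s\ne0$, and condition on the other vectors. By regularity, $u_s$ is confined to an affine subspace of dimension at most $\dim U+\sigma n/4\le n-3\sigma n/4$. This has probability at most $q^{D+2-3\sigma n/4}$.

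The annihilator of $U$ also has dimension at most $(1-\sigma)n$, so the same argument applies to the $\varphi_i'$. Therefore, except with probability $2q^{D+2-\sigma n/2}$, the $u'_i$ are independent modulo $U$ and the $\varphi'_i$ are independent on $U$.

Assume that this is so. For $v\in U$ we have
$$\pi v=v+\sum_ic_iu'_i,\qquad c_i=\pm\varphi'_i\Bigl(v+\sum_{i'<i}c_{i'}u'_{i'}\Bigr).$$
Thus $\pi v\in U$ if and only if all $c_i$ vanish, that is, if and only if all $\varphi'_i(v)$ vanish. The left side of (\ref{upper}) is therefore $\rho(U,\pi U)=2\kappa\ge8\eta n-8r$, and (\ref{upper}) fails.

We conclude that $\Pr(x'\in\mathcal E_j\mid x)\le2q^{D+2-\sigma n/2}$ for every $x\in\mathcal E_j$. By (\ref{cs}), the same bound holds for $\Pr(x\in\mathcal E_j)$. Now sum over $j<J$.
\end{proof}

To supply the subspace $Y$, we use the observation behind Norton's irreducibility test \cite{P}. We also use the fact that a non-trivial commutator in $F_d$ is never a proper power \cite{Sc}.

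\begin{thm}\label{irreducible}
If $H\le F_d$ is nonabelian, then $H(x)$ is irreducible on $V$ with probability $1-o(1)$.
\end{thm}

\begin{proof}
After conjugating $H$, we may assume that it contains words $w,w'$ as above. Fix $\epsilon>0$. By Proposition~\ref{isolated} there is $B$ such that, with probability at least $1-\epsilon$, the characteristic polynomial of $w(x)$ has an irreducible factor of degree at most $B$.

Call a non-zero vector \emph{short} if it is killed by a non-zero polynomial in $w(x)$ of degree at most $B$. If $0<U<V$ is $H(x)$-invariant, our factor occurs in $U$ or in $V/U$. So either $U$ or its annihilator in $V^*$ contains a short vector. As $V^*$ is a twist of $V$, it suffices to show that, with probability $1-o(1)$, no short vector lies in a proper invariant subspace of $V$.

Let $\Sigma$ be the set of products of at most $R$ factors from $\{w,w'\}$, and let $T$ be a fixed tree containing $\Sigma$ and $w^B$. Fix $v\ne0$, and partition $G^d$ according to the value of $(g(x)v)_{g\in T}$. Each part is a cylinder of depth $|T|$. It determines whether $v$ is short, and it determines the span $Y$ of the vectors $g(x)v$, $g\in\Sigma$.

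If $\dim Y<R$, the spans obtained from products of at most $0,1,\ldots,R$ factors cannot increase strictly. Then $Y$ is invariant under $w(x)$ and $w'(x)$, and the part contains no typical $x$, by Proposition~\ref{small}. To all other parts we apply Proposition~\ref{pinned}. So the probability that $x$ is typical, $v$ is short, and $v$ lies in a proper invariant subspace is at most $q^{-\sigma n/3}\Pr(v\text{ is short})$. By Lemma~\ref{regular}, the sum of these bounds over $v$ is at most $q^{3|T|+3-\sigma n/3}=o(1)$.
\end{proof}

\section{The Main Theorem}

We use Aschbacher's theorem in the form of \cite[Theorem~1.2.1]{KL}: every maximal subgroup of $G$ belongs to one of the geometric classes $\cC_1,\ldots,\cC_8$, or to the class $\mathcal S$ of absolutely irreducible subgroups which are almost simple modulo scalars. The following estimate is of a standard kind; compare \cite{FG}.

\begin{lemma}\label{few}
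The elements of all maximal subgroups of $G$ in $\cC_6\cup\cC_7\cup\mathcal S$ have $q^{o(n)}$ characteristic polynomials altogether.
\end{lemma}

\begin{proof}
By \cite{GLT}, $G$ has $O(n^6+n\log q)$ conjugacy classes of maximal subgroups, so it suffices to consider one subgroup $M$. If $M\in\cC_6$, then $|M|\le qn^{O(\log n)}$. If $M\in\cC_7$, then $M$ lies in the image of $\GL_a(q)\wr S_b$, where $n=a^b$ and $a,b\ge2$. This wreath product has at most $b!\,q^{ab}=q^{o(n)}$ conjugacy classes.

Let $M\in\mathcal S$, with socle $S$ modulo scalars. The class number $k(M)$ is at most $n\,|\mathrm{Out}(S)|\,k(S)$, so we may assume that $|S|$ is large. If $S=A_m$, then $m\le n+2$ by \cite[5.3.7]{KL}, and $k(S)=e^{O(\sqrt n)}$.

If $S$ is of Lie type of rank $r$ over $\F_{q_1}$, then $k(S)\le(6q_1)^r$ by \cite{LP}, so $k(M)\le nq_1^{O(r)}$. When $p\nmid q_1$, the Landazuri--Seitz bounds \cite[5.3.9]{KL} give $q_1^r\le n^{O(1)}$. When $p\mid q_1$, Liebeck's bound $|S|<q^{3n}$ \cite[5.2.4]{KL} gives $r^2\log q_1=O(n\log q)$. The description of fields of definition in \cite[5.4.6, 5.4.7]{KL} gives $\log q_1=O(\log n\log q)$. Multiplying these, we obtain $r\log q_1=O(\sqrt{n\log n}\,\log q)$.
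\end{proof}

\begin{proof}[Proof of Theorem~\ref{classical}]
We may assume that $H=\langle h_1,h_2\rangle$ and, after conjugation, that $w=[h_1,h_2]\neq1$ is cyclically reduced. Let $L$ be the total length of $h_1$ and $h_2$. Take $c$ from Proposition~\ref{fibers}, and put $k_0=\lceil4/c\rceil$ and $k=k_0!$. Fix $\epsilon>0$.

Outside an event of probability $\epsilon+o(1)$, the tuple $x$ is sparse and $w(x)$ has $k$-isolated eigenvalues $\lambda,\lambda'$ of distinct prime degrees. Assume this, and suppose that $H(x)$ lies in a maximal subgroup $M$. We show that each class of $M$ is impossible or occurs with probability $o(1)$.

\emph{Class $\cC_1$.} Here $M$ is reducible, and Theorem~\ref{irreducible} applies.

\emph{Class $\cC_2$.} Here $M$ permutes the summands of $V=V_1\oplus\cdots\oplus V_b$, where $b\ge2$ and $\dim V_1=n/b$. The stabilizer $H_1$ of $V_1$ in $H$ has index at most $b$. Put $j=\lceil2\log_2b\rceil$. At least $b$ of the $2^j$ positive words of length $j$ in $h_1,h_2$ lie in one coset of $H_1$. So $H_1$ has at least $b$ elements of length at most $2jL$, whereas a cyclic subgroup of $F_d$ has at most $4jL+1$.

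If $b>4jL+1$, two of these elements fail to commute, and Proposition~\ref{small}, applied to $V_1$, gives $b\le48d(4jL)^2$. In either case $b$ is at most a constant $b_0$ depending only on $d$ and $L$. The intersection of all subgroups of index at most $b_0$ in $H$ is a fixed nonabelian group which preserves $V_1$, and Theorem~\ref{irreducible} applies to it.

\emph{Class $\cC_3$.} Here $M\le\GL_{n/b}(q^b).b$ for a prime $b$, so the commutator $w(x)$ is $\F_{q^b}$-linear. If $P$ is the minimal polynomial of a simple eigenvalue, then $\ker P(w(x))$ is an $\F_{q^b}$-space of dimension $\deg P$ over $\F_q$. So $b$ divides the degrees of both $\lambda$ and $\lambda'$, which is impossible.

\emph{Class $\cC_4$.} Here $w(x)=g_1\otimes g_2$ with $g_1\in\GL_b(q)$, $g_2\in\GL_{n/b}(q)$ and $2\le b\le\sqrt n$. Suppose $b\le k_0$. Then the eigenvalues $\gamma_1,\ldots,\gamma_b$ of $g_1$ lie in $\F_{q^k}$. We may write $\lambda=\gamma_1\mu$ with $\mu$ an eigenvalue of $g_2$. Then $(\gamma_2/\gamma_1)\lambda$ is a further eigenvalue of $w(x)$, counted with multiplicity, contrary to (i) and (ii). The values $b>k_0$ allow at most $nq^{2n/k_0}\le nq^{cn/2}$ characteristic polynomials, so Proposition~\ref{fibers} applies.

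\emph{Class $\cC_5$.} Here $M$ is conjugate into $\F_q^\times\GL_n(q_0)$ for a proper subfield $\F_{q_0}$. The commutator $w(x)$ is conjugate into $\GL_n(q_0)$, so $\lambda^{q_0}$ is an eigenvalue, contrary to (ii).

\emph{Classes $\cC_6$, $\cC_7$ and $\mathcal S$.} Combine Lemma~\ref{few} with Proposition~\ref{fibers}.

\emph{Class $\cC_8$.} If $G$ is linear, $M$ preserves a non-degenerate bilinear or Hermitian form up to scalars, and $w(x)$ preserves it exactly. Then $\lambda^{-1}$ or $\lambda^{-\sqrt q}$ is an eigenvalue, contrary to (iii). The only other case is $G=\Sp_n(q)$ with $p=2$ and $M=\mathrm O^\pm_n(q)$. Then $H(x)$ preserves a line in $V^{\mathrm{quad}}$, contrary to Proposition~\ref{small}.

Hence $\Pr(H(x)\ne G)\le\epsilon+o(1)$, and $\epsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the classification, and by passing to subsequences, we need only consider groups of Lie type of bounded rank, classical groups of rank tending to infinity, and alternating groups. The first case is the known result quoted in the introduction \cite{BGGT2,BGL}. The second follows from Theorem~\ref{classical} on factoring out the center.

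For the third, let $x$ be uniform in $S_n^2$, and consider the functions of mean zero on $6$-tuples of distinct points. By strong convergence for stable representations \cite[\S3.4]{CGTV}, the norm of $\sum_{i=1}^2(w_i(x)+w_i(x)^{-1})$ on this space converges in probability to the corresponding norm in the regular representation of $F_2$. As $w_1,w_2$ freely generate a free group, the limit is $2\sqrt3<4$. So with probability $1-o(1)$ the group $\langle w_1(x),w_2(x)\rangle$ is $6$-transitive, and therefore contains $A_n$. Conditioning on $x\in A_n^2$ multiplies the probability of failure by at most $4$.
\end{proof}

\end{document}
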